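\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{nrem}{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Cosp}{\mathrm{Cosp}}
\newcommand{\Spin}{\mathrm{Spin}}
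\newcommand{\BSpin}{\mathrm{BSpin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\bP}{\mathrm{bP}}
\newcommand{\oH}{\mathrm{H}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{On moduli spaces of manifolds and Milnor's exotic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected manifold of dimension $4m-1\ge7$ and $\Sigma$ a homotopy sphere bounding a parallelisable manifold. We prove that $M$ and $M\sharp\Sigma$ have equivalent moduli spaces once both carry the structure given by their tangential $2$-type. For simply connected $M$, this structure is an orientation or a spin structure. No primes are inverted and no range of degrees is imposed. In particular, Milnor's exotic spheres admit transitive homotopy coherent actions of $\Spin(4m)$. The main step is to show that, in dimensions at least five, the moduli space of manifolds is a principal bundle over the moduli space of their $\Disc$-presheaves.
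\end{abstract}

\maketitle

How much of the smooth structure of a closed manifold $M$ is remembered by the space $\BDiff(M)$ that classifies smooth bundles with fibre $M$? The basic test case is the passage from $M$ to its connected sum with a homotopy sphere $\Sigma\in\Theta_d$. After inverting the order of $\Sigma$, this has no effect on the classifying space of the identity component, by Dwyer--Szczarba \cite{DS}. Krannich \cite{Kra} proved the analogous statement for the homology of $\BDiff^+(M)$ in the stable range, for simply connected $M$ of even dimension at least six. He also constructed infinite families of homotopy spheres for which it fails integrally.

Even dimensions miss the best known exotic spheres: those in the subgroup $\bP_{4m}\subset\Theta_{4m-1}$ of boundaries of parallelisable manifolds \cite{KM}. This group contains Milnor's original examples \cite{Mil}, and its order grows superexponentially with $m$. We show that for these spheres a much stronger comparison holds. It is an equivalence of spaces, and nothing needs to be inverted.

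To state it, let $M$ be a closed connected $d$-manifold and $\Fr^\theta(M)$ the universal cover of a component of its frame bundle. This is a principal bundle over $M$ for a Lie group $K$ that is locally isomorphic to $\GL_d(\bfR)$. The map $\theta\colon BK\to\BO(d)$ is the \emph{tangential $2$-type} of $M$. We write $\Diff^\theta(M)$ for the group of diffeomorphisms together with a $K$-equivariant lift of their derivative to $\Fr^\theta(M)$. It is a covering group of an open subgroup of $\Diff(M)$. If $M$ is simply connected, it is $\Diff^+(M)$ when $M$ is not spin, and the usual double cover $\Diff^{\Spin}(M)$ of $\Diff^+(M)$ when $M$ is spin.

\begin{bigthm}\label{thm:A}
Let $M$ be a closed connected manifold of dimension $4m-1\ge7$ and $\Sigma\in\bP_{4m}$. There is an equivalence
\[\BDiff^\theta(M)\simeq\BDiff^\theta(M\sharp\Sigma).\]
It is covered by a fibre homotopy equivalence of the universal bundles that preserves the vertical tangent bundles.
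\end{bigthm}

\begin{bigcor}\label{cor:B}
Let $M$ and $\Sigma$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item If $M$ is simply connected and not spin, then $\BDiff^+(M)\simeq\BDiff^+(M\sharp\Sigma)$. In particular, the integral rings of characteristic classes of oriented bundles with fibres $M$ and $M\sharp\Sigma$ are isomorphic.
\item If $M$ is simply connected and spin, then $\BDiff^{\Spin}(M)\simeq\BDiff^{\Spin}(M\sharp\Sigma)$, and the two spaces $\BDiff^+$ have isomorphic $\bfZ[\frac12]$-cohomology rings.
\item In all cases, $\BDiff(M)$ and $\BDiff(M\sharp\Sigma)$ have equivalent $2$-connected covers.
\end{enumerate}
\end{bigcor}

For example, let $M$ be the nontrivial linear $S^5$-bundle over $S^2$ and $\Sigma$ the generator of $\Theta_7$ bounding the $E_8$-plumbing. Milnor's $\lambda$-invariant \cite{Mil} vanishes for $M$ but not for $M\sharp\Sigma$. These two manifolds are thus not diffeomorphic, although their groups of orientation-preserving diffeomorphisms have equivalent classifying spaces.

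For $M=S^d$, Theorem~\ref{thm:A} transports the rotations of the round sphere to $\Sigma$. In this case its hypothesis is also necessary.

\begin{bigcor}\label{cor:C}
A homotopy sphere $\Sigma$ of dimension $4m-1\ge7$ lies in $\bP_{4m}$ if and only if there is a smooth $\Sigma$-bundle over $\BSpin(4m)$ that is fibre homotopy equivalent to the universal sphere bundle $\BSpin(4m-1)\to\BSpin(4m)$.
\end{bigcor}

Such a bundle is a homotopy coherent action of $\Spin(4m)$ on $\Sigma$ which is transitive in the homotopical sense. If $\Sigma$ is exotic, it cannot come from a true action, since a closed connected $d$-manifold whose isometry group has dimension $d(d+1)/2$ is a round sphere or a real projective space. Homotopy coherent actions of cyclic groups on exotic spheres that are not true actions were recently found by Krannich--Randal-Williams \cite{KRW26}.

We deduce Theorem~\ref{thm:A} from a general result on the \emph{$\Disc$-presheaf} $E_M$ of a manifold, the diagram of its framed configuration spaces. The fibre of $M\mapsto E_M$ on moduli spaces is the \emph{$\Disc$-structure space} $S^{\Disc}(M)$ of Krannich--Kupers \cite{KK}. They showed that in dimensions at least five its homotopy type depends only on the tangential $2$-type, and that it is not contractible if $M$ is spin. We show that these fibres form a principal bundle.

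\begin{bigthm}\label{thm:D}
Let $M$ be a closed connected manifold of dimension $d\ge5$ with tangential $2$-type $\theta$. There is a grouplike monoid $\cG\simeq S^{\Disc}(M)$ such that the map
\[\left\{\begin{array}{c}\text{closed $d$-manifolds with a}\\ \text{$2$-connected $\theta$-structure}\end{array}\right\}\lra\left\{\begin{array}{c}\text{$\Disc$-presheaves with a}\\ \text{$2$-connected $\theta$-structure}\end{array}\right\}\]
of moduli spaces is a principal $\cG$-bundle over each component that it hits. In particular, if $M'$ is closed and $E_M\simeq E_{M'}$, then $\BDiff^\theta(M)\simeq\BDiff^\theta(M')$, compatibly with the underlying fibrations and their vertical tangent bundles.
\end{bigthm}

So although $\Diff(M)\to\Aut(E_M)$ is usually not an equivalence, the presheaf $E_M$ determines the homotopy type of $\BDiff^\theta(M)$. To apply this, we need $E_{M\sharp\Sigma}\simeq E_M$ for $\Sigma\in\bP_{4m}$. Krannich--Kupers--Mezher \cite{KKM} proved this after bounding the number of points in the configurations, and asked whether the bound can be removed. We remove it in Section~\ref{sec:milnor}. Their argument rests on the failure of residual finiteness of mapping class groups \cite{KRW20}, which Gripaios--Randal-Williams \cite{GrRW} have also used to show that topological field theories do not detect Milnor spheres.

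\begin{nrem}\
\begin{enumerate}
\item Theorem~\ref{thm:A} fails for the full diffeomorphism groups. The group $\pi_0\Diff(S^7)$ has order $4$. A generator $\Sigma\in\Theta_7$ has no orientation-reversing diffeomorphism, so $\pi_0\Diff(\Sigma)$ has order at most $2$.
\item We do not know whether $\Diff^{\Spin}$ can be replaced by $\Diff^+$ in the equivalence of Corollary~\ref{cor:B}(ii). Nor do we treat Kervaire spheres, the remaining boundaries of parallelisable manifolds.
\end{enumerate}
\end{nrem}

\section{$\Disc$-presheaves and their structure spaces}
This section recalls the framework of Krannich--Kupers and puts it in the form that we need. We work with $\infty$-categories, write $\cS$ for the category of spaces, and write $|\mathcal C|$ for the classifying space of $\mathcal C$.

\subsection{$\Disc$-presheaves}
Let $\Disc_d$ be the category of finite disjoint unions of copies of $\bfR^d$ and smooth embeddings, and $\Disc_{d,\le k}$ the full subcategory of unions of at most $k$ copies. A $d$-manifold $M$ defines a presheaf $E_M=\Emb(-,M)$ on $\Disc_d$. The space of maps between the restrictions of $E_M$ and $E_{M'}$ to $\Disc_{d,\le k}$ is the stage $T_k\Emb(M,M')$ of embedding calculus, for $k\le\infty$ \cite{BW13}. Any presheaf $X$ has an underlying space $X(\bfR^d)_{h\mathrm O(d)}$ over $\BO(d)$. For $X=E_M$, this is $M$ with its tangent bundle.

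\subsection{Structure spaces}
Let $\Bord$ be the $(\infty,1)$-category of closed $(d-1)$-manifolds and compact bordisms. By \cite{KK} and \cite[Thm\,A, Prop.\,5.10]{KKop}, there are functors
\[\Bord\overset{E}{\lra}\Mod\lra\Cosp(\cS_{/\BO(d)}).\]
Here $\Mod$ is the $(\infty,1)$-category of algebras and bimodules in unital presheaves on $\Disc_d$, and the last term is the category of cospans. On endomorphisms of $\varnothing$, the first functor is $M\mapsto E_M$ and the second takes underlying spaces. The composite sends a bordism to the cospan given by its boundary inclusions and its tangent bundle. We set
\[\cN=\Bord_{\varnothing/}\qquad\text{and}\qquad\cP=\Bord\times_{\Mod}\Mod_{E(\varnothing)/}.\]
Both are left fibrations over $\Bord$, so the functor $q\colon\cN\to\cP$ induced by $E$ is a left fibration. Its fibre over $q(M)$ is by definition the structure space $S(M)=S^{\Disc}_\partial(M)$. Transport in $q$ makes this into a functor $S\colon\cN\to\cS$.

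By isotopy extension, taking interiors identifies $\cN$ with the category whose objects are interiors of compact $d$-manifolds and whose morphisms are embeddings. Closed manifolds are included. We use the following result from \cite[Thm\,A and \S5]{KK}.

\begin{thm}[Krannich--Kupers]\label{thm:KK}
For $d\ge5$, the functor $S$ sends every embedding that induces an equivalence on tangential $2$-types to an equivalence.
\end{thm}

\subsection{Tangential structures}
Fix $d\ge5$ and the tangential $2$-type $\theta\colon BK\to\BO(d)$ of a closed connected $d$-manifold. A \emph{$\theta$-structure} on a $d$-manifold $M$ is a principal $K$-bundle $\Fr^\theta(M)\to M$ with an equivariant map to the frame bundle. A \emph{$\theta$-embedding} or \emph{$\theta$-immersion} is an embedding or immersion of codimension zero with an equivariant lift of its derivative. We call a $\theta$-manifold \emph{admissible} if $\Fr^\theta(M)$ is connected and simply connected. Equivalently, the map $M\to BK$ is $2$-connected.

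Sending a cospan out of $\varnothing$ to its middle term defines a functor $\cP\to\cS_{/\BO(d)}$, whose composite with $q$ takes a manifold to its tangent classifier. Pull back $\cN$ and $\cP$ to the full subcategory of $\cS_{/BK}$ on the $2$-connected maps. The result is a left fibration
\begin{equation}\label{eq:q}
q\colon\cA\lra\cX
\end{equation}
with the same fibres as before. Here $\cA$ is the category of admissible $\theta$-manifolds that are interiors of compact manifolds, and $\theta$-embeddings. By Theorem~\ref{thm:KK}, the functor $S$ inverts all morphisms of $\cA$. Restricting \eqref{eq:q} to the fibres over $\varnothing\in\Bord$ gives the map in Theorem~\ref{thm:D}, and the component of $M$ in its source is $\BDiff^\theta(M)$.

\section{Connected sums without a base point}
A point of $S(D^d)$ can be implanted in a manifold $M$ after choosing a disc in $M$, but a bundle of manifolds need not contain a family of discs. The following result shows that no choice is needed.

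\begin{thm}\label{thm:contractible}
The classifying space $|\cA|$ is contractible.
\end{thm}

To prove this, we glue a fixed manifold $N$ to every $M\in\cA$. Gluing at several points would create new loops, so we glue along thickened graphs, and we show that there is a contractible space of ways to do so. The strategy is modelled on the spaces of surgery data of Galatius--Randal-Williams \cite{GRW}.

\subsection{Thickened graphs}
Let $N$ be the union of the handles of index at most $2$ in a compact admissible manifold. Then $N$ is admissible. It is obtained from its boundary by attaching handles of index at least $d-2\ge3$, so $\partial N$ is connected and $\pi_1\partial N\cong\pi_1N$. In $\partial N$ we choose
\begin{enumerate}
\item pairwise disjoint, compact, connected $1$-handlebodies $Q_v$ of codimension zero, for $v\in\bfN$, such that $\pi_1Q_v\to\pi_1\partial N$ is onto, together with spines $C_v\subset\partial Q_v$;
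\item pairwise disjoint $1$-handles $H_{vw}$ from $Q_v$ to $Q_w$, one for each pair $v\ne w$, that meet the handlebodies only in two small feet centred at points of $C_v$ and $C_w$.
\end{enumerate}
These can be chosen one at a time, because removing a thickened graph from a manifold of dimension $d-1\ge4$ changes neither $\pi_0$ nor $\pi_1$.

For a finite nonempty set $J\subset\bfN$, let $Q_J$ be the union of the $Q_v$ and $H_{vw}$ with $v,w\in J$. Let $C_J\subset Q_J$ be the union of the corresponding spines and cores. Fix a collar $\partial N\times[0,1]\subset N$, and enlarge $N$ by an external collar $\partial N\times[-1,0]$. Then $T_J=Q_J\times[-1,1]$ inherits a $\theta$-structure. It can be shrunk by an isotopy into any neighbourhood of the graph $C_J=C_J\times\{0\}$, keeping this graph fixed.

\begin{lem}\label{lem:graphs}
For $M\in\cA$, the space $\colim_J\Emb^\theta(T_J,M)$ is contractible. Here $J$ ranges over the finite nonempty subsets of $\bfN$, and the maps are the restrictions.
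\end{lem}

\begin{proof}
Let $Z_J$ be the space of $\theta$-immersions $T_J\to M$ that are injective on $C_J$. A compact family of these consists of embeddings on a common neighbourhood of $C_J$. By shrinking, the inclusion $\Emb^\theta(T_J,M)\subset Z_J$ is therefore a weak equivalence. So the colimit is the realisation
\[\|Z\|=\Big(\bigsqcup_JZ_J\times\Delta^J\Big)\Big/\sim.\]
We show that every map $S^r\to\|Z\|$, $r\ge-1$, extends over $D=D^{r+1}$.

\smallskip\noindent\emph{Step 1: systems.} A \emph{system} on $D$ consists of a finite family of open sets $(O_a)_{a\in I}$ with labels $\lambda(a)\in\bfN$, such that distinct members with the same label are disjoint, and of continuous maps
\[e_\alpha\colon\overline{O_\alpha}\lra Z_{\lambda(\alpha)}\qquad\text{for all }\varnothing\ne\alpha\subset I\text{ with }O_\alpha=\textstyle\bigcap_{a\in\alpha}O_a\neq\varnothing\]
that are compatible with restriction. Using a partition of unity as barycentric coordinates, a system defines a map to $\|Z\|$ on any compact set that it covers. Its homotopy class does not depend on the partition of unity, so it does not change when further open sets are added.

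Every map $S^r\to\|Z\|$ arises in this way up to homotopy, from a system that covers $\partial D$. Indeed, only finitely many of its barycentric coordinates $t_v$ are nonzero. We take the sets $\{t_v>\varepsilon\}$ for small $\varepsilon>0$ and extend them radially over a collar. It thus suffices to enlarge a given system to one that covers $D$.

\smallskip\noindent\emph{Step 2: a local extension.} Fix an unused label $w$. We claim that each $x\in D$ has a neighbourhood $U_x$ such that every open $O\subset U_x$ can be added to the system with label $w$.

Let $\Lambda\subset M$ be the finite union of the graphs $e_\alpha(x)(C_{\lambda(\alpha)})$ over all $\alpha$ with $x\in\overline{O_\alpha}$. As $\Fr^\theta(M)$ is connected, Smale--Hirsch theory provides a $\theta$-immersion $e'\colon T_{\{w\}}\to M$. By general position, we may assume that $e'$ embeds $C_w$ in the complement of $\Lambda$. For each $a$ with $x\in\overline{O_a}$, we can for the same reason extend $e_{\{a\}}(x)\sqcup e'$ to a $\theta$-immersion over $H_{\lambda(a)w}\times[-1,1]$. By general position, we can arrange that the interiors of the cores of these handles are embedded and avoid each other, as well as $\Lambda\cup e'(C_w)$. For each $\alpha$ with $x\in\overline{O_\alpha}$, these maps combine with $e_\alpha(x)$ to a point of $Z_{\lambda(\alpha)\cup\{w\}}$.

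Restriction maps between spaces of immersions have local sections. So the extension over $H_{\lambda(a)w}\times[-1,1]$ can be varied continuously with $e_{\{a\}}(y)$ for $y\in\overline{O_a}$ near $x$, keeping $e'$ fixed. Injectivity on a compact graph is an open condition on immersions. Hence any small enough neighbourhood $U_x$ whose closure misses all $\overline{O_\alpha}\not\ni x$ has the claimed property.

Note that finitely many pairwise disjoint open sets, each contained in some $U_x$, can be added simultaneously with the label $w$.

\smallskip\noindent\emph{Step 3: induction on dimension.} Suppose that the system covers the complement of a compact polyhedron $Y\subset D$. Initially we take $Y=D$. Triangulate $Y$ so finely that each simplex lies in some $U_x$. Choose pairwise disjoint open neighbourhoods in $D$ of the open simplices of top dimension, each contained in some $U_x$, and add them with the label $w$. The new system covers the complement of a polyhedron of smaller dimension. After at most $r+2$ repetitions, it covers $D$.
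\end{proof}

\subsection{Proof of Theorem~\ref{thm:contractible}}
Let $\mathrm{Tw}$ be the poset of pairs $J\subset J'$ of finite nonempty subsets of $\bfN$. It has a morphism $(J_0\subset J_0')\to(J_1\subset J_1')$ if $J_0\subset J_1\subset J_1'\subset J_0'$. Define a topologically enriched category $\cE$ as follows. Its objects are triples $(M,J\subset J',e)$ with $M\in\cA$ and $e\in\Emb^\theta(T_{J'},M)$. A morphism consists of a morphism in $\mathrm{Tw}$ and a $\theta$-embedding $f\colon M_0\to M_1$ such that $fe_0$ restricts to $e_1$.

By isotopy extension, $\cE\to\cA\times\mathrm{Tw}$ models the left fibration classified by $(M,J\subset J')\mapsto\Emb^\theta(T_{J'},M)$. The projection $(J\subset J')\mapsto J'$ from a twisted arrow category is cofinal. So Lemma~\ref{lem:graphs} shows that the forgetful functor induces an equivalence
\begin{equation}\label{eq:forget}
|\cE|\simeq\colim_{M\in\cA}\ \colim_{J'}\ \Emb^\theta(T_{J'},M)\overset{\simeq}{\lra}|\cA|.
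\end{equation}

To an object of $\cE$ we associate the $\theta$-manifolds
\[M^-=M\setminus e(Q_{J'}\times[0,1])\qquad\text{and}\qquad M^+=M^-\cup_U\big(\inte N\cup\inte Q_J\times(-1,0]\big).\]
The union is taken along $U=\inte Q_J\times(-1,0)$, which maps to $M^-$ by $e$. In other words, we remove a thickened graph from $M$, glue $N$ to the resulting boundary along $Q_J$, and take the interior. In particular, both $M^-$ and $M^+$ are interiors of compact manifolds.

The manifold $M^-$ is admissible because graphs have codimension at least $3$. The second piece of $M^+$ is admissible because $N$ is. Since $Q_J$ is connected and surjects onto $\pi_1N$, the space $\Fr^\theta(U)$ is connected. So $\Fr^\theta(M^+)$ is the union of two simply connected open sets with connected intersection, and $M^+$ is admissible by van Kampen's theorem.

Along a morphism of $\cE$, the set $J'$ shrinks and $J$ grows. Hence $M^-$ and $M^+$ define enriched functors $\cE\to\cA$, and the inclusions
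\[M\longleftarrow M^-\lra M^+\longleftarrow\inte N\]
are natural transformations. The last functor is constant, so the equivalence \eqref{eq:forget} is nullhomotopic. This proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:D}}
Let $\cG$ be the monoid of endofunctors of $\cA$ over $\cX$. Since \eqref{eq:q} is a left fibration, $\cG$ is a space. It is the space of sections of the left fibration $\cA\times_{\cX}\cA\to\cA$ classified by $S$, so
\[\cG\simeq\lim_{\cA}S.\]
The functor $S$ inverts all morphisms, and $|\cA|$ is contractible by Theorem~\ref{thm:contractible}. Thus for every $M\in\cA$, the evaluation map
\begin{equation}\label{eq:orbit}
\cG\lra S(M)=q^{-1}(q(M)),\qquad g\longmapsto g(M)
\end{equation}
is an equivalence.

Let $g\in\cG$. The objects $M$ and $g(M)$ lie in the same fibre. Applying \eqref{eq:orbit} to $g(M)$, we find $h\in\cG$ with $hg(M)\simeq M$ in this fibre. Applying it to $M$, we conclude $hg\simeq\mathrm{id}$. Every element of $\pi_0\cG$ thus has a left inverse, so $\cG$ is grouplike. It acts on $\cA$ over $\cX$, and hence over $\Bord$. Restricting to the fibres over $\varnothing\in\Bord$ gives an action on the moduli space of closed admissible manifolds. By \eqref{eq:orbit}, this action is principal.

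Finally, suppose that $M$ and $M'$ are closed and $E_M\simeq E_{M'}$. This equivalence induces a homotopy equivalence over $\BO(d)$, along which we transport the $\theta$-structure of $M$. Then $M'$ defines a point of $S(M)$, so $M'\simeq g(M)$ for some $g\in\cG$. The self-equivalence $g$ restricts to an equivalence $\BDiff^\theta(M)\simeq\BDiff^\theta(M')$. It lies over $\cX$, hence over $\cS_{/\BO(d)}$, which is the asserted compatibility.\qed

\section{The $\Disc$-presheaf of a Milnor sphere}\label{sec:milnor}
To deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:D}, it remains to prove the following. It answers \cite[Question 1.2]{KKM} in dimensions $4m-1$.

\begin{thm}\label{thm:presheaf}
For $M$ and $\Sigma$ as in Theorem~\ref{thm:A}, we have $E_{M\sharp\Sigma}\simeq E_M$.
\end{thm}

Put $n=2m-1\ge3$ and $P=\sharp^g(S^n\times S^n)$ for some $g\ge2$. Fix a disc $D=D^{2n}\subset P$, and write $\Gamma=\pi_0\Diff^+(P)$. In this section we use the version of $\Disc_{2n}$ with orientation-preserving embeddings. For $1\le k\le\infty$, let $A_k$ be the automorphism group of the restriction of $E_P$ to $\Disc_{2n,\le k}$. The \emph{finite residual} $\fr(H)$ of a group $H$ is the intersection of its subgroups of finite index. It is preserved by homomorphisms, and it does not change on passing to a subgroup of finite index.

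The sphere $\Sigma$ defines an element $f_\Sigma\in\Gamma$ by means of $\Theta_{2n+1}\cong\pi_0\Diff_\partial(D)$. The manifold $M\sharp\Sigma$ is obtained by cutting $M$ along a copy of $P$ inside a disc and regluing by $f_\Sigma$. We use two results of Krannich--Kupers--Mezher.
\begin{enumerate}
\item If $f_\Sigma$ is trivial in $\pi_0A_\infty$, then $E_{M\sharp\Sigma}\simeq E_M$ \cite[Thm\,2.2]{KKM}.
\item We have $f_\Sigma\in\fr(\Gamma)$ for $\Sigma\in\bP_{4m}$ \cite[Thm\,2.3]{KKM}.
\end{enumerate}
Mezher \cite{Mez} showed that $\pi_0A_k$ is residually finite for $k<\infty$, so $f_\Sigma$ dies there. It could still survive in $\lim^1\pi_1A_k$. To control this term, we pass to a central extension.

\subsection{A central extension}
For an oriented $2n$-manifold $U$, let $R(U)$ be the space of nullhomotopies of
\[U\lra\BSO(2n)\overset{p_m}{\lra}K(\bfZ,2n+2).\]
The space $R(P)$ is a torsor over $\Map(P,K(\bfZ,2n+1))$. It is thus connected, with $\pi_1R(P)=\bfZ$ and $\pi_2R(P)=0$. The group $A_1$ of self-equivalences of $P$ over $\BSO(2n)$ acts on it.

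For a group $H$ mapping to $A_1$, let $\check H$ be the homotopy stabiliser of a point of $R(P)$. There is an exact sequence
\begin{equation}\label{eq:check}
0\lra\pi_1\check H\lra\pi_1H\overset{\kappa}{\lra}\bfZ\lra\pi_0\check H\lra\pi_0H\lra1.
\end{equation}
Here $\kappa\in\oH^2(BH;\bfZ)$ is, up to sign, the fibre integral of $p_m$, and the image of $\bfZ$ is central. We write $\check\Gamma$ for $\pi_0\check H$ in the case $H=\Diff^+(P)$. The next lemma adapts the argument of \cite{KRW20}.

\begin{lem}\label{lem:deligne}
The map $\bfZ\to\check\Gamma$ is injective, and $\fr(\check\Gamma)\to\fr(\Gamma)$ is surjective.
\end{lem}

\begin{proof}
By Kreck \cite{Kre}, the image of $\Gamma\to\Sp_{2g}(\bfZ)$ has finite index. Its kernel $I$ is finite if $n\equiv1\pmod4$, in which case we set $\Gamma'=\Gamma$. If $n\equiv3\pmod 4$, the class $p_{m/2}$ of the universal vertical tangent bundle defines an element of $\oH^1(\Gamma;\oH^n(P;\bfZ))$. Choose a cocycle $c$ representing it. Again by \cite{Kre}, the homomorphism $c|_I$ has finite kernel and cokernel, and we set $\Gamma'=c^{-1}(0)$. This subgroup is the stabiliser of $0$ in an affine action, and $\Gamma'I$ is a stabiliser in the finite set $\oH^n(P;\bfZ)/c(I)$. In both cases, $\Gamma'\to\Sp_{2g}(\bfZ)$ therefore has finite kernel and an image of finite index.

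Consider a $P$-bundle $W$ over a closed oriented surface $F$, with monodromy in $\Gamma'$. For degree reasons, the only rational Pontryagin class below $p_m$ that could be nonzero is $p_{m/2}\in\oH^{n+1}(W;\bfQ)\cong\oH^1(F;\oH^n(P;\bfQ))$. It vanishes by the choice of $\Gamma'$. By Hirzebruch's theorem, the signature of $W$ is thus a fixed nonzero multiple of $\langle\kappa,[F]\rangle$. By Meyer \cite{Mey}, it also equals $\pm4\langle c_1,[F]\rangle$, where $c_1\in\oH^2(\Sp_{2g}(\bfZ);\bfZ)$ classifies the pullback of the universal cover of $\Sp_{2g}(\bfR)$.

Taking $F=S^2$ shows that $\kappa$ vanishes in \eqref{eq:check}. This proves the first claim. It also shows that $\kappa$ descends to $\oH^2(\Gamma;\bfZ)$, where it classifies $\check\Gamma$. Taking general $F$ and using that $\Gamma'$ is finitely generated, we find nonzero integers $u,v$ with $u\kappa=vc_1$ in $\oH^2(\Gamma';\bfZ)$.

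Let $L_v$ be the central extension of $\Sp_{2g}(\bfZ)$ classified by $vc_1$, and denote the generators of all central subgroups $\bfZ$ by $z$. Deligne \cite{Del} proved that $z^2\in\fr(L_1)$ for $g\ge2$, so $z^{2v}\in\fr(L_v)$. The preimage $\check\Gamma'\subset\check\Gamma$ of $\Gamma'$ maps to $L_v$ with $z\mapsto z^u$, with finite kernel $\Phi$, and with image of finite index. In any finite quotient of $\check\Gamma'$, the element $z^{2v}$ therefore lies in the image of $\Phi$. Hence $z^{2v|\Phi|}\in\fr(\check\Gamma)$.

It follows that $z$ generates a finite normal subgroup of the residually finite group $\check\Gamma/\fr(\check\Gamma)$. The quotient by this subgroup is again residually finite. It is the quotient of $\Gamma$ by the image of $\fr(\check\Gamma)$, so this image contains $\fr(\Gamma)$.
\end{proof}

\subsection{Residual finiteness}
We show that $\pi_0\check A_\infty$ is residually finite. For the finite stages we follow the method of \cite{Mez}.

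\begin{lem}\label{lem:finite}
For $k<\infty$, the group $\pi_0\check A_k$ is residually finite, and $\pi_1\check A_k$ is finitely generated.
\end{lem}

\begin{proof}
Let $X$ be the restriction of $E_P$ to $\Disc_{2n,\le k}$, and view $R$ as a presheaf on this category. It is right Kan extended from $\Disc_{2n,\le1}$, so $\Map(X,R)\simeq R(P)$. Thus $\check A_k$ is the automorphism group of $X$ over $R$.

We first note that $X$ is a finite colimit of representable presheaves. By compactness of $P^k$, there are finitely many open sets $U_i\subset P$ such that any $k$ points lie in one of them, and each is a finite disjoint union of small geodesically convex balls. The framed configuration spaces of the $U_i$ form open covers of those of $P$, for up to $k$ points. So $X$ is the finite colimit of the presheaves of the intersections of the $U_i$. These intersections are finite unions of discs. For a union of more than $k$ discs, we repeat the argument with the cover by unions of $k$ of its components.

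The values of $R$ are products of Eilenberg--Mac Lane spaces. The values of $X$ are principal $\SO(2n)^j$-bundles over simply connected configuration spaces. All of them are connected and nilpotent of finite type. For such a space $Y$, put
\[Y_s=\prod_{p\le s}\tau_{\le s}(\mathbf F_p)_sY,\]
where $(\mathbf F_p)_s$ is the $s$th stage of the Bousfield--Kan tower \cite{BK}. Then $Y_s$ is $\pi$-finite, and $\widehat Y=\lim_sY_s$ is the profinite completion of $Y$. We apply these functors objectwise to presheaves.

Call a map $Y\to Y'$ \emph{good} if it is injective on $\pi_0$, and each component of $Y$ is nilpotent of finite type and maps to a component of $Y'$ by profinite completion. Good maps are closed under pullbacks. The condition on individual components follows from the Mayer--Vietoris sequence, because profinite completion of finitely generated nilpotent groups is exact and preserves intersections of subgroups \cite{RSZ}. The components of a pullback that lie over given components of the factors correspond to double cosets in a finitely generated nilpotent group. Such double cosets are closed in the profinite topology \cite{LW}, which gives injectivity on $\pi_0$.

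As $X$ is a finite colimit of representables, the map
\[\Map_{/R}(X,X)\lra\Map_{/\widehat R}(X,\widehat X)\simeq\lim_s\Map_{/R_s}(X,X_s)\]
is a finite limit of good maps, so it is good. This gives the claim about $\pi_1$. The terms of the last limit are $\pi$-finite, so $\pi_0\Map_{/R}(X,X)$ injects into the limit of the finite sets $\pi_0\Map_{/R_s}(X,X_s)$. The group $\pi_0\check A_k$ acts on these sets by precomposition, and each nontrivial element moves the canonical map $X\to X_s$ for some $s$. So this group is residually finite.
\end{proof}

Let $P^\circ=P\setminus\inte D$. Its handle dimension is $n\le2n-3$, so the connectivity of $\Emb^+(P^\circ,P)\to T_k\Emb^+(P^\circ,P)$ tends to infinity with $k$ \cite{GK,GW}. Let $A_D$ be the group of invertible elements in $T_\infty\Emb_\partial(D,D)$. Isotopy extension for embedding calculus \cite[Thm\,6.1]{KnK} gives a map of fibre sequences
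\begin{equation}\label{eq:isotopy}
\begin{array}{ccccc}
\Diff_\partial(D)&\lra&\Diff^+(P)&\lra&\Emb^+(P^\circ,P)\\
\downarrow&&\downarrow&&\|\\
A_D&\lra&A_\infty&\lra&\Emb^+(P^\circ,P).
\end{array}
\end{equation}
The rows remain fibre sequences if each of the four groups $H$ is replaced by $\check H$.

\begin{lem}\label{lem:disc}
The group $\pi_0\check A_D$ is residually finite.
\end{lem}

\begin{proof}
Let $E_{2n}$ be the operad of little $2n$-discs. By \cite{BW18} (see also \cite{KKop}), the fibre of the derivative map $T_\infty\Emb_\partial(D,D)\to\Omega^{2n}\SO(2n)$ is $\Omega^{2n+1}\Aut(E_{2n})$.

The map $A_D\to A_1$ factors over the group $H=\Omega^{2n}\SO(2n)$ of gauge transformations supported in $D$. The group $\pi_0H=\pi_{2n+1}\BSO(2n)$ is finite. On $\pi_1H=\pi_{4m}\BSO(2n)$, the map $\kappa$ evaluates $p_m$, so it is a rational isomorphism. By \eqref{eq:check}, both $\pi_0\check H$ and $\pi_1\check H$ are finite. The fibre sequence of $\check A_D\to\check H$ now shows that a finite index subgroup of $\pi_0\check A_D$ is the quotient of a subgroup of $\pi_{2n+1}\Aut(E_{2n})$ by a finite group. So it suffices to prove that $\pi_{2n+1}\Aut(E_{2n})$ is residually finite.

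The space $\Map(E_{2n},E_{2n})$ is the limit of the mapping spaces $\Map_{\le k}(E_{2n},E_{2n})$ of operads truncated in arity $k$. The layers of this tower are relative section spaces over finite complexes with fibres of finite type \cite{GoW}. So the groups
\[\Pi_{i,k}=\pi_i\big(\Map_{\le k}(E_{2n},E_{2n}),\mathrm{id}\big),\qquad i\ge2,\]
are finitely generated. Moreover, $\Pi_{i,k}\otimes\bfQ\cong\pi_i\Map_{\le k}(E_{2n},E_{2n}^{\bfQ})$ by \cite[\S7]{KK}. Fresse--Turchin--Willwacher \cite[Cor.\,5, 6]{FTW} computed the homotopy groups of $\Map(E_{2n},E_{2n}^{\bfQ})$ at the canonical map. They vanish in degrees $2n\le i<6n-6$, and this range contains $i=2n+2$.

The tower of finite-dimensional vector spaces $\Pi_{2n+2,k}\otimes\bfQ$ thus has limit zero, so it is pro-zero. Hence $\Pi_{2n+2,l}\to\Pi_{2n+2,k}$ has finite image for $l\gg k$. The Mittag-Leffler condition follows, so $\lim^1_k\Pi_{2n+2,k}=0$. We conclude that $\pi_{2n+1}\Aut(E_{2n})\cong\lim_k\Pi_{2n+1,k}$. This is a limit of finitely generated abelian groups, so it is residually finite.
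\end{proof}

\begin{prop}\label{prop:rf}
The group $\pi_0\check A_\infty$ is residually finite.
\end{prop}

\begin{proof}
Consider the subgroup
\[\Delta=\ker\big(\pi_0\check A_\infty\to\lim_k\pi_0\check A_k\big)\cong{\lim_k}^1\pi_1\check A_k.\]
By Lemma~\ref{lem:finite}, it suffices to show $\Delta=0$. The groups $\pi_1\check A_k$ are finitely generated abelian. As $\lim^1$ is right exact and vanishes on towers of finite groups, $\Delta$ is divisible.

An element of $\Delta$ fixes the class of the inclusion in $\pi_0T_k\Emb^+(P^\circ,P)$ for all $k<\infty$, and hence in $\pi_0\Emb^+(P^\circ,P)$. By \eqref{eq:isotopy}, the group $\Delta$ therefore lies in the image of $\pi_0\check A_D\to\pi_0\check A_\infty$.

We claim that this map has finite kernel. Write $\check\Gamma_D=\pi_0\check H$ for $H=\Diff_\partial(D)$. By \eqref{eq:isotopy}, the kernel in question is the image of $\ker(\check\Gamma_D\to\check\Gamma)$. The image of $\bfZ$ has finite index in $\check\Gamma_D$, because $\Theta_{2n+1}$ is finite, and it injects into $\check\Gamma$ by Lemma~\ref{lem:deligne}. This proves the claim.

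By Lemma~\ref{lem:disc}, the image of $\pi_0\check A_D$ is thus residually finite. Its divisible subgroup $\Delta$ must be trivial.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:presheaf}]
By Lemma~\ref{lem:deligne}, the element $f_\Sigma\in\fr(\Gamma)$ lifts to $\fr(\check\Gamma)$. This lift dies in $\pi_0\check A_\infty$ by Proposition~\ref{prop:rf}. So $f_\Sigma$ is trivial in $\pi_0A_\infty$, and the gluing result recalled above applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:B}]
Theorem~\ref{thm:A} follows by combining Theorems~\ref{thm:D} and~\ref{thm:presheaf}. The equivalences in (i) and (ii) of the corollary are special cases. In the spin case, the map $\BDiff^{\Spin}(M)\to\BDiff^+(M)$ has fibre $B\bfZ/2$, so it is an isomorphism on $\bfZ[\frac12]$-cohomology. Part (iii) holds because $\Diff^\theta(M)\to\Diff(M)$ is a covering of an open subgroup.
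\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
If $\Sigma\in\bP_{4m}$, the required bundle is classified by
\[\BSpin(4m)\lra\BDiff^{\Spin}(S^{4m-1})\simeq\BDiff^{\Spin}(\Sigma),\]
where the first map is given by rotations and the second by Theorem~\ref{thm:A}.

Conversely, suppose that such a bundle exists. Let $V$ be the external sum of $m$ quaternionic Hopf bundles over $B=(S^4)^m$. This is a spin bundle of rank $4m$ with Euler number $\pm1$. By pullback, we obtain a smooth $\Sigma$-bundle over $B$ with a fibre homotopy equivalence to the sphere bundle $\mathrm S(V)$. Its normal invariant is a map $\mathrm S(V)\to\mathrm G/\mathrm O$, which restricts on a fibre to the normal invariant of $\Sigma$.

Now consider the cofibre sequence $B_+\to B^V\to\mathrm S(V)_+\wedge S^1$. The top cell of $B$ splits off stably. It maps to the bottom cell of the Thom space $B^V$ with degree the Euler number, so this bottom cell lifts stably to $B_+$. By exactness, the inclusion $S^{4m-1}\to\mathrm S(V)$ of a fibre is stably nullhomotopic. As $\mathrm G/\mathrm O$ is an infinite loop space, the normal invariant of $\Sigma$ vanishes. Hence $\Sigma$ bounds a parallelisable manifold.
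\end{proof}

\begin{rem}
The examples of \cite{Kra} are detected by the \emph{collar twist} $\SO(d)\to\BDiff(M,D^d)$, the connecting map of the fibration $\BDiff^+(M,*)\to\BSO(d)$. For $M=\Sigma\in\bP_{4m}$, pulling back the bundle constructed above to its own total space gives a lift of $\BSpin(d)\to\BSO(d)$ to $\BDiff^+(\Sigma,*)$. So the collar twist of $\Sigma$ is nullhomotopic on $\Spin(d)$, as it is for the standard sphere.
\end{rem}

\end{document}
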